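\documentclass[reqno,letterpaper,oneside]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand\E{\operatorname{\mathbb E{}}}
\renewcommand\Pr{\operatorname{\mathbb P{}}}
\newcommand{\eps}{\epsilon}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\Ind}{\mathrm{Ind}}
\newcommand{\Spar}{\mathrm{Spar}}

\title{Note on the Sparsification Lemma}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The sparsification lemma of Impagliazzo, Paturi and Zane writes any $k$-CNF formula on $n$ variables
as a disjunction of at most $2^{\eps n}$ $k$-CNF formulas with at most $\Delta n$ clauses each.
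The smallest possible $\Delta=\Delta(k,\eps)$ was known to be at most $O(k^2\eps^{-1}\log(1/\eps))^{k-1}$,
and it was open whether the dependence on $k$ can be improved.
We prove that $\Delta=O(\eps^{-1}\log(1/\eps))^{k-1}$ is enough and that $\Delta=\Omega(1/\eps)^{k-1}$ is necessary,
so that $\Delta=2^{\Theta(k)}$ for every small fixed $\eps$.
For the original set-system form of the lemma, we also show that the upper bound has the right order of magnitude for every fixed $k$.
The main tool is a greedy process that runs through several random classes of the ground set.
\end{abstract}

\section{Introduction}
A $k$-family on a set $X$ is a family $\cH$ of subsets of $X$, each of size at most $k$.
We write $\Ind(\cH)$ for the collection of its independent sets, i.e., of the subsets of $X$ that contain no member of $\cH$.
Let $\Spar(k,\eps)$ be the least $\Delta$ such that, for all $n\ge1$, every $k$-family $\cH$ on an $n$-element set admits a decomposition
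\begin{equation}\label{eq:dec}
\Ind(\cH)=\Ind(\cG_1)\cup\cdots\cup\Ind(\cG_t) \qquad\text{with } t\le 2^{\eps n},
\end{equation}
where each $\cG_i$ is a $k$-family with at most $\Delta n$ members.
The sparsification lemma of Impagliazzo, Paturi and Zane~\cite{IPZ} says that $\Spar(k,\eps)$ is finite
(they state it for hitting sets, the complements of independent sets).
An assignment satisfies a CNF formula exactly when its set of false literals contains no clause.
Hence every $k$-CNF on $n$ variables is a disjunction of at most $2^{\eps n}$ $k$-CNFs with at most $2\,\Spar(k,\eps/2)\,n$ clauses each.
This is one of the basic tools of fine-grained complexity~\cite{Ned},
and its quantitative form enters the running time of the recent subexponential SAT algorithms, see~\cite{Maj}.

The bound in~\cite{IPZ} is doubly exponential in $k$.
In 2006, Calabro, Impagliazzo and Paturi~\cite{CIP} lowered it to $(k/\eps)^{O(k)}$.
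The sharpest form of their argument gives $\Spar(k,\eps)\le (Ck^2\eps^{-1}\log(1/\eps))^{k-1}$,
see~\cite[Lemma~3.5]{Ned} and also~\cite{Cal}; for fixed $\eps$ this is $k^{\Theta(k)}$.
In the other direction, the CNF-to-DNF conversion of Miltersen, Radhakrishnan and Wegener~\cite{MRW},
applied to a conjunction of disjoint parities, gives the lower bound $2^{\Omega(\min\{k,1/\eps\})}$ when $k$ and $1/\eps$ are large.
Further limits to sparsification are due to Santhanam and Srinivasan~\cite{SS}.
In his 2026 survey, Nederlof~\cite[Section~3.2]{Ned} asks whether the dependence on $k$ can be improved.

We answer this question by removing $k$ from the base of the upper bound altogether, and we show that little more is possible.
All logarithms are natural.
\begin{theorem}\label{thm:main}
There are constants $C,c>0$ such that, for all integers $k\ge2$ and reals $0<\eps\le10^{-4}$,
\[
\Bigl(\frac{c}{\eps}\max\Bigl\{1,\frac{\log(1/\eps)}{k}\Bigr\}\Bigr)^{k-1}
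\;\le\;\Spar(k,\eps)\;\le\;
\Bigl(\frac{C\log(1/\eps)}{\eps}\Bigr)^{k-1}.
\]
The upper bound holds for all $0<\eps\le1/2$.
\end{theorem}
Thus $\Spar(k,\eps)=2^{\Theta(k)}$ for small fixed $\eps$, and $\Spar(k,\eps)=\Theta((\eps^{-1}\log(1/\eps))^{k-1})$ for fixed $k$.
Section~\ref{sec:remarks} contains the lower bounds, as well as algorithmic and bounded-degree versions of the upper bound.

We derive the upper bound by iterating Lemma~\ref{lem:main} below.
A \emph{down-set} is a non-empty family $\cD$ that is closed under taking subsets.
Given $\cD$, we say that a set $U$ is \emph{blocked} by $W\in\cD$ if $W\cup U\notin\cD$.
We call $\cG$ a \emph{cover} of $\cH$ if each member of $\cH$ contains a member of $\cG$,
and each member of $\cG$ is contained in a member of $\cH$.
\begin{lemma}\label{lem:main}
Set $K=150^3$, and let $k\ge1$ and $0<\delta\le1$.
Let $\cD$ be a down-set and $\cH$ a $k$-family on an $n$-element set $X$, with $\cH\cap\cD=\emptyset$.
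Then there are a set $W\in\cD$ with $|W|\le2\delta n$ and a cover $\cG$ of $\cH$ with $|\cG|\le2(K/\delta)^{k-1}n$
such that every member of $\cG$ is blocked by $W$.
\end{lemma}
\begin{proof}[Proof of the upper bound in Theorem~\ref{thm:main}]
Set $\delta=\eps/(40\log(1/\eps))$, $C=80K$ and $\cD_1=\Ind(\cH)$.
As long as $\cD_i$ is non-empty, apply Lemma~\ref{lem:main} to $\cD_i$ and $\cH$ to obtain $W_i$ and $\cG_i$,
and put $\cD_{i+1}=\{I\in\cD_i: W_i\not\subseteq I\}$, which is again closed under taking subsets.
The sets $W_i\in\cD_i\setminus\cD_{i+1}$ are distinct, so the number of rounds is at most
\begin{equation}\label{eq:count}
\sum_{j\le2\delta n}\binom nj\le\Bigl(\frac{e}{2\delta}\Bigr)^{2\delta n}\le2^{\eps n}.
\end{equation}
Each $\cG_i$ has the required size, and $\Ind(\cG_i)\subseteq\Ind(\cH)$ because $\cG_i$ is a cover of $\cH$.
Conversely, any $I\in\Ind(\cH)$ lies in $\cD_i\setminus\cD_{i+1}$ for some $i$, so that $W_i\subseteq I$.
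Then $W_i\cup U\in\cD_i$ for all $U\subseteq I$, and therefore $I\in\Ind(\cG_i)$.
\end{proof}

We find the set $W$ of Lemma~\ref{lem:main} greedily.
Fix an order on $X$, and let $\sigma=(V_1,\ldots,V_r)$ be a sequence of subsets of $X$, which we call classes.
Starting from the empty set, examine the elements of $V_1$ in order, then those of $V_2$, and so on,
adding an element to the current set whenever the result belongs to $\cD$.
Let $W(\sigma)\in\cD$ be the final set.
We write $X_\delta$ for a subset of $X$ that contains each element independently with probability $\delta$,
and we set $w_\delta(\cG)=\sum_{U\in\cG}\delta^{|U|-1}$.
\begin{theorem}[Main technical estimate]\label{thm:greedy}
For any $k\ge1$ and $0<\delta\le1$ there are $r\ge0$ and $\delta_1,\ldots,\delta_r>0$,
depending only on $k$ and $\delta$, with $\sum_i\delta_i\le\delta$ and the following property.
Given $\cD$ and $\cH$ as in Lemma~\ref{lem:main}, one can assign to each $\sigma=(V_1,\ldots,V_r)$ a cover $\cG(\sigma)$ of $\cH$,
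whose members are disjoint from $W(\sigma)$ and blocked by $W(\sigma)$, in such a way that
\[
\E w_\delta(\cG(\sigma))\le K^{k-1}n
\]
when the classes are independent and $V_i$ is distributed as $X_{\delta_i}$.
\end{theorem}
\begin{proof}[Proof of Lemma~\ref{lem:main}]
We have $\E|W(\sigma)|\le\delta n$ and $|\cG(\sigma)|\le\delta^{1-k}w_\delta(\cG(\sigma))$.
By Markov's inequality, each of the two size bounds fails with probability less than $1/2$, so some $\sigma$ satisfies both.
\end{proof}

The proofs in~\cite{IPZ,CIP} branch on sunflower-like configurations until \emph{every} non-empty set has small codegree,
and the thresholds that make all these branchings affordable grow with $k$.
We instead use more random classes than seem necessary and,
as Bell, Chueluecha and Warnke~\cite{BCW} did to improve the sunflower bound, rely on linearity of expectation rather than on success in every instance.
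(Only the first occurrence of an element affects $W(\sigma)$, so our classes act as a random partition of a small part of $X$.)
Here no individual set has to behave well, and the spare classes let us plant different parts of a set at different times.

The counting of minimal fragments below goes back to Alweiss, Lovett, Wu and Zhang~\cite{ALWZ},
Frankston, Kahn, Narayanan and Park~\cite{FKNP}, and Park and Pham~\cite{PP}.
The closest precursor of Theorem~\ref{thm:greedy} is the lemma of Lovett, Wu and Zhang~\cite{LWZ} on mild random restrictions.
It concerns uniformly random restrictions, which may falsify a CNF outright, whereas we must stay inside an arbitrary down-set.
The sets $W_i$ are fingerprints in the sense of the container method~\cite{KW,CS},
whose kinship with sparsification is discussed in~\cite{KKN}.
Container lemmas with good dependence on $k$ are known~\cite{CS,CC},
but they do not require the independent set to avoid the cover, which is the main point here.

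\begin{proof}[Proof of Theorem~\ref{thm:greedy}]
We use the following stability property of the greedy process.
\begin{quote}
$(*)$ Suppose that the elements of a set $S$ with $W(\sigma)\cup S\in\cD$ are inserted into classes of $\sigma$.
Then at every moment, the current set of the new run consists of the current set of the old run and the inserted elements examined so far.
\end{quote}
This follows by induction along the run.
Inserted elements and previously accepted elements are accepted, since the current set stays inside $W(\sigma)\cup S$.
Previously rejected elements are rejected again, since $\cD$ is a down-set.

We argue by induction on $k$. For $k=1$ take $r=0$ and $\cG=\cH$, which consists of at most $n$ singletons.
For $k\ge2$ set $\ell=\lfloor(2k+1)/3\rfloor$ and $\gamma=\delta/4$. Then
\begin{equation}\label{eq:ell}
1\le k-\ell\le\ell,\qquad 2k-2\ell-1\le\ell,\qquad \ell-1\le\tfrac23(k-1).
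\end{equation}
Our sequence has four independent stages, $\sigma=(Y,\sigma',Z,\sigma'')$.
Here $Y$ and $Z$ are single classes distributed as $X_\gamma$,
while $\sigma'$ and $\sigma''$ are copies of the random sequence for the parameters $(\ell,\gamma)$.
Let $W_1\subseteq W_2\subseteq W_3\subseteq W_4=W(\sigma)$ be the current sets after the four stages.

\emph{The cover.}
Let $\cH'$ consist of all sets of size at most $\ell$ that are disjoint from $W_1$ and blocked by $W_1$.
The second stage is the greedy process for the down-set $\{S\subseteq X: W_1\cup S\in\cD\}$.
So the induction hypothesis, applied for each value of $Y$, gives a cover $\cG'=\cG'(Y,\sigma')$ of $\cH'$
whose members are disjoint from $W_2$ and blocked by $W_2$.
Define $\cH''$ and $\cG''$ in the same way from the fourth stage, with $W_3,W_4$ in place of $W_1,W_2$. Then
\begin{equation}\label{eq:IH}
\E w_\gamma(\cG')\le K^{\ell-1}n\qquad\text{and}\qquad\E w_\gamma(\cG'')\le K^{\ell-1}n.
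\end{equation}
A \emph{minimal fragment} is an inclusion-minimal member of $\{T\setminus W_3:T\in\cH\}$; any such set is blocked by $W_3$.
Let $\cR=\cR(Y,\sigma',Z)$ be the family of minimal fragments that contain no member of $\cH''$.
Every $U\in\cR$ thus satisfies
\begin{equation}\label{eq:rigid}
W_3\cup S\in\cD\quad\text{for all } S\subseteq U \text{ with } |S|\le\ell.
\end{equation}
In particular $|U|>\ell$. Moreover $U\cap(Y\cup Z)=\emptyset$,
since by~\eqref{eq:rigid} any element of $U$ examined in the first three stages would have been accepted.

Each member of $\cH$ contains a minimal fragment, which either lies in $\cR$ or contains a member of $\cG''$.
Hence those members of $\cG''\cup\{U\setminus W_4:U\in\cR\}$ that are contained in a member of $\cH$ form a cover $\cG$ of $\cH$.
Its members are disjoint from $W_4$ and blocked by $W_4$.
Given the first three stages, the elements of $U\in\cR$ occur in $\sigma''$ independently, each with probability at most $\gamma$.
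The conditional expectation of $\gamma^{-|U\cap W_4|}$ is therefore at most $2^k$, and so
\begin{equation}\label{eq:G}
\E w_\gamma(\cG)\le\E w_\gamma(\cG'')+2^k\E w_\gamma(\cR).
\end{equation}
We claim that
\begin{equation}\label{eq:key}
\E w_\gamma(\cR)\le3^k\E w_\gamma(\cG').
\end{equation}
This completes the induction step, since \eqref{eq:ell}, \eqref{eq:IH}, \eqref{eq:G} and $6^k+1\le37^{k-1}$ then give
\[
\E w_\delta(\cG)\le4^{k-1}\E w_\gamma(\cG)\le4^{k-1}(6^k+1)K^{\ell-1}n\le\bigl(148K^{2/3}\bigr)^{k-1}n\le K^{k-1}n.
\]

\emph{Planting.}
To prove~\eqref{eq:key}, fix $\sigma'$ and an order on $\cH$, and write $\mu(Y,Z)$ for the probability of the outcome $(Y,Z)$.
We map each triple $(Y,Z,U)$ with $U\in\cR(Y,\sigma',Z)$ to a triple $(Y^*,Z^*,A)$ with $A\in\cG'(Y^*,\sigma')$.
Throughout, $W_1,W_2,W_3$ refer to the run on $(Y,\sigma',Z)$.

Let $T$ be the first member of $\cH$ contained in $W_3\cup U$. Minimality of $U$ gives $T\setminus W_3=U$.
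Let $P$ consist of the first $k-\ell$ elements of $U$, and set $Y^*=Y\cup P$.
By \eqref{eq:ell}, \eqref{eq:rigid} and~$(*)$, the two stages of the run on $(Y^*,\sigma')$ end with $W_1\cup P$ and $W_2\cup P$.
The set $T\setminus(W_1\cup P)$ has at most $\ell$ elements and is blocked by $W_1\cup P$,
so it contains a member of $\cG'(Y^*,\sigma')$. Choose one such member $A$.
Then $A$ is disjoint from $W_2\cup P$ and blocked by $W_2\cup P$, and
\[
A\setminus U\subseteq W_3\setminus W_2\subseteq Z.
\]
It follows that the subset $P\cup(A\cap U)$ of $U$ is blocked by $W_3$.
By~\eqref{eq:rigid} it has more than $\ell$ elements, so $|A\cap U|\ge2\ell+1-k$ and
\begin{equation}\label{eq:small}
|U\setminus A|\le2k-2\ell-1\le\ell.
\end{equation}
Now set $Q=U\setminus(A\cup P)$ and $Z^*=(Z\cup Q)\setminus A$.
In passing from $(Y,Z)$ to $(Y^*,Z^*)$ we have added the elements of $P\cup Q=U\setminus A$ and removed those of $A\setminus U$.
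The total size has thus grown by $|U|-|A|>0$, which multiplies the probability by $(\gamma/(1-\gamma))^{|U|-|A|}$. Hence
\begin{equation}\label{eq:weight}
\gamma^{|U|-1}\mu(Y,Z)\le\gamma^{|A|-1}\mu(Y^*,Z^*).
\end{equation}

\emph{Decoding.}
Each triple $(Y^*,Z^*,A)$ has at most $3^k$ preimages.
Indeed, first specify the subset $A\setminus U$ of $A$, in at most $2^{|A|}$ ways.
Adding it to $Z^*$ gives $Z\cup Q$, so we can run the greedy process on $(Y\cup P,\sigma',Z\cup Q)$.
By \eqref{eq:rigid}, \eqref{eq:small} and~$(*)$, the result is $W_3\cup(U\setminus A)$.
Its union with $A$ is $W_3\cup U$, which determines $T$.
Next specify the disjoint subsets $P$ and $Q$ of $T\setminus A$, in at most $3^{k-|A|}$ ways.
This determines $Y$, $Z$ and $U=P\cup Q\cup(A\cap U)$.

Summing~\eqref{eq:weight} over all triples $(Y,Z,U)$ and averaging over $\sigma'$ now yields~\eqref{eq:key}.
\end{proof}

\section{Remarks}\label{sec:remarks}
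With a larger constant $C$, the decomposition~\eqref{eq:dec} can be computed deterministically,
in time $2^{\eps n}$ times a polynomial in $n+|\cH|$.
We may assume that $|\cH|>2^k$, as otherwise we can output $\cH$.
Run the iteration from the proof of Theorem~\ref{thm:main} with $\eps/3$ in place of $\eps$,
and in round $i$ try every $W\in\cD_i$ with $|W|\le2\delta n$.
Given $W$, scan through $\cH$, and whenever $T\in\cH$ contains no set chosen so far, choose all subsets of $T$ that are blocked by $W$.
No two members that trigger a choice share a blocked subset,
so the resulting cover is at most $2^k$ times larger than the smallest cover by blocked sets. Keep the best $W$.
Membership in $\cD_i$ is decided by comparison with $\cH$ and $W_1,\ldots,W_{i-1}$.
By~\eqref{eq:count}, the numbers of rounds, of candidates $W$ and of earlier sets $W_j$ are each at most $2^{\eps n/3}$,
which gives the time bound.

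We can also bound all degrees, as in~\cite[Lemma~3.5]{Ned}.
If $|\cG|\le\Delta n$, then the set $L$ of elements lying in more than $k\Delta/\eps$ members of $\cG$ has size at most $\eps n$.
For each $L'\subseteq L$, form the family consisting of the singletons of $L\setminus L'$
and the sets $U\setminus L'$ with $U\in\cG$ and $U\cap L\subseteq L'$.
The independent sets of these families together make up $\Ind(\cG)$.
After halving $\eps$, we obtain~\eqref{eq:dec} with each element in at most $\eps^{-1}(C'\eps^{-1}\log(1/\eps))^{k-1}$ members of each $\cG_i$,
for an absolute constant $C'$. For fixed $\eps$ this is again $2^{O(k)}$.

Our algorithm uses exponential space, and the parts of its decomposition may overlap, so it does not directly apply to counting problems.
Also, when $k$ and $1/\eps$ both grow, Theorem~\ref{thm:main} leaves a gap of $O(\min\{k,\log(1/\eps)\})$ in the base.

It remains to prove the lower bound in Theorem~\ref{thm:main}, which is the combination of the next two lemmas.
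The first, proved in the appendix, applies even to decompositions into arbitrary $k$-CNFs on the same variables.
Here we identify subsets of $X$ with truth assignments,
so that $\Ind(\cG)$ is the solution set of the formula $\bigwedge_{U\in\cG}\bigvee_{x\in U}\neg x$.
\begin{lemma}\label{lem:random}
For any $k\ge2$, any $0<\eps\le10^{-4}$ and all sufficiently large $n$, there is a $k$-family $\cH$ on $n$ elements with the following property.
If $\Ind(\cH)$ is the union of the solution sets of at most $2^{\eps n}$ $k$-CNFs,
then one of them has more than $(10^{-5}/\eps)^{k-1}n$ clauses.
\end{lemma}
The second shows that for set systems the logarithm is needed, with its full exponent.
\begin{lemma}\label{lem:sharp}
For any $k\ge2$, any $0<\eps\le e^{-20k}$ and all sufficiently large $n$, there is a $k$-family $\cH$ on $n$ elements
such that every decomposition~\eqref{eq:dec} has $\max_i|\cG_i|\ge\bigl(10^{-4}\log(1/\eps)/(k\eps)\bigr)^{k-1}n$.
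\end{lemma}
\begin{proof}
Let $h$ be the largest integer with $4^h/h<1/(8k\eps)$, and set $q=4^h$. The assumption on $\eps$ ensures $h\ge6k$.
By maximality $4q\ge(h+1)/(8k\eps)\ge\eps^{-1/2}$, so $h+1\ge\log(1/\eps)/3$ and $q\ge\log(1/\eps)/(96k\eps)$.

Let $X_0,\ldots,X_{k-1}$ be disjoint copies of $\mathbb F_2^{2h}\setminus\{0\}$.
Let $\cH_0$ consist of all transversals $\{x_0,\ldots,x_{k-1}\}$ with $\langle x_0,x_i\rangle=1$ for every $i\ge1$,
so that $|\cH_0|=(q-1)(q/2)^{k-1}$.
Take independent uniformly random $h$-dimensional subspaces $Y_1,\ldots,Y_{k-1}$ of $\mathbb F_2^{2h}$.
Let $I$ consist of the non-zero vectors of $Y_1\cup\cdots\cup Y_{k-1}$ in $X_0$, and of the non-zero vectors of $Y_i^\perp$ in $X_i$ for $i\ge1$.
Clearly $I\in\Ind(\cH_0)$.
We claim that if each member of $\cH_0$ contains a member of $\cG$, and $|\cG|\le|\cH_0|/2$, then
\begin{equation}\label{eq:block}
\Pr(I\in\Ind(\cG))\le2^{-h/2}.
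\end{equation}

At least half of the members of $\cH_0$ have a proper subset in $\cG$.
So for some $j$, the family $\cT$ of transversals of $(X_i)_{i\ne j}$ that contain a member of $\cG$ satisfies
$|\cT|\ge|\cH_0|/(2k(q-1))=(q/2)^{k-1}/(2k)$.
Set $Z_i=Y_i^\perp\setminus\{0\}$ for $i\notin\{0,j\}$, and $Z_0=Y_j\setminus\{0\}$ if $j\ne0$.
The sets $Z_i\subseteq I\cap X_i$ with $i\ne j$ are independent, and each consists of the $z=2^h-1$ non-zero vectors of a uniformly random $h$-dimensional subspace.
Let $N$ count the members of $\cT$ in the box $\prod_{i\ne j}Z_i$. Then $\E N\ge z^{k-1}/(k2^k)$.
Since $(z-1)/(q-2)\le z/(q-1)$, the events that two disjoint transversals lie in the box have non-positive covariance.
Each transversal in the box meets at most $kz^{k-2}$ transversals in the box, so $\operatorname{Var}N\le kz^{k-2}\E N$.
Chebyshev's inequality gives $\Pr(N=0)\le k^22^k/z\le2^{3k-h}\le2^{-h/2}$, which proves~\eqref{eq:block}.

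Let $\cH$ consist of $b=\lfloor n/(kq)\rfloor\ge n/(2kq)$ disjoint copies of $\cH_0$, padded with isolated elements,
and let $J\in\Ind(\cH)$ be the union of independent copies of $I$, one for each copy of $\cH_0$.
In a decomposition~\eqref{eq:dec} we may assume that no $\cG_i$ contains the empty set,
and each member of $\cH$ must contain a member of each $\cG_i$.
If $|\cG_i|\le b|\cH_0|/4$, then \eqref{eq:block} applies in at least $b/2$ of the copies, whence
$\Pr(J\in\Ind(\cG_i))\le2^{-hb/4}<2^{-\eps n}$.
This cannot hold for all $i$, so some $\cG_i$ has more than
$b|\cH_0|/4\ge(q/2)^{k-1}n/(16k)\ge(q/64)^{k-1}n$ members.
\end{proof}

\small
\normalsize

\appendix
\section*{Appendix: Lemma~\ref{lem:random}}
We take $\cH$ at random, and use that there are too few sparse formulas for any of them to fit $\cH$ well.
\begin{proof}[Proof of Lemma~\ref{lem:random}]
Let $|X|=n$, and let $\mu$ be the distribution of $X_{5\eps}$.
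Call $\cA\subseteq2^X$ \emph{large} if $\mu(\cA)\ge8^{-\eps n}/4$.
We first show that for every large $\cA$ there is a set $S=S(\cA)$ with $|S|\ge n/2$
such that at most $n^{k-1/2}$ tuples in $S^k$ are \emph{exceptional}, meaning that no member of $\cA$ contains all their entries.

Choose a non-empty $\cB\subseteq\cA$ that maximizes $\log\mu(\cB)-n^{-1/4}|\bigcup\cB|$, and set $S=\bigcup\cB$. Then
\[
e^{-5\eps(n-|S|)}\ge\mu(\cB)\ge e^{-n^{3/4}}\mu(\cA),
\]
so $n-|S|\le(\frac15\log8+o(1))n\le n/2$.
Call a tuple in $S^j$ \emph{heavy} if the members of $\cB$ containing its entries have measure at least $(2n)^{-j}\mu(\cB)$.
The empty tuple is heavy.
Given a heavy $j$-tuple with $j<k$, let $L$ be the set of $x\in S$ that extend it to a tuple which is not heavy.
The members of $\cB$ that contain the given tuple and avoid $L$ have measure at least $\frac12(2n)^{-j}\mu(\cB)\ge(2n)^{-k}\mu(\cB)$.
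The choice of $\cB$ therefore forces $|L|\le kn^{1/4}\log(2n)$.
Hence at most $k^2n^{k-3/4}\log(2n)\le n^{k-1/2}$ tuples in $S^k$ fail to be heavy, and heavy tuples are not exceptional.

Set $m=\lfloor\eps(10\eps)^{-k}n\rfloor$ and $m'=2^{-k-1}m$, so that $m'\ge(20\eps)^{1-k}n/41\ge12n$.
Sample $m$ independent uniform tuples from $X^k$, and let $\cH$ consist of their sets of entries. Consider the following events.
\begin{enumerate}
\item[(i)] $\mu(\Ind(\cH))\ge4^{-\eps n}/4$.
\item[(ii)] For each $S\subseteq X$ with $|S|\ge n/2$, at least $m'$ of the samples lie in $S^k$.
\item[(iii)] For each $k$-CNF with at most $m'/(8k)$ clauses and a large solution set $\cA$,
fewer than $m'$ of the samples are exceptional tuples of $S(\cA)^k$.
\end{enumerate}
The sets of size at most $10\eps n$ have measure at least $1/2$,
and each of them is independent with probability at least $(1-(10\eps)^k)^m\ge4^{-\eps n}$.
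Thus $\E\mu(\Ind(\cH))\ge4^{-\eps n}/2$, and since $\mu\le1$, event~(i) has probability at least $4^{-\eps n}/4$.
By the Chernoff bound, (ii) fails with probability at most $2^ne^{-m'/4}\le e^{-2n}$.
There are at most $(n^{2k})^{m'/(8k)}=n^{m'/4}$ formulas to consider in~(iii),
so this event fails with probability at most $n^{m'/4}\cdot2^mn^{-m'/2}=e^{-\omega(n)}$.
We may therefore fix an outcome that satisfies (i)--(iii).

Suppose that $\Ind(\cH)$ is the union of the solution sets of at most $2^{\eps n}$ $k$-CNFs.
By~(i), one of these solution sets $\cA$ is large.
If its formula had at most $m'/(8k)$ clauses, then by (ii) and~(iii) some sample would be a non-exceptional tuple of $S(\cA)^k$.
A member of $\cA$ would then contain a member of $\cH$, contradicting $\cA\subseteq\Ind(\cH)$.
So the number of clauses exceeds $m'/(8k)\ge(20\eps)^{1-k}n/(328k)\ge(10^{-5}/\eps)^{k-1}n$.
\end{proof}

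\end{document}
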